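\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\pos}{pos}

\numberwithin{equation}{section}

\begin{document}

\title[Undecidability of conciseness and laws of finite groups]{Undecidability of conciseness and laws of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A group word $w$ is concise if the verbal subgroup $w(G)$ is finite in every group $G$ in which $w$ has only finitely many values.
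We show that no algorithm can recognize the concise words.
In fact they do not form a recursively enumerable set, even when the number of variables is bounded.
The proof goes through a family of words whose conciseness is governed by the laws of finite groups, and this leads to a second result: it is undecidable whether every finite group satisfying one given law satisfies another given law.
\end{abstract}

\maketitle

\section{\bf Introduction}

\vskip 0.4 true cm

The aim of this paper is to show that the problem of determining which group words are concise, which goes back to P.\ Hall, has no algorithmic solution.
We deduce this from a statement about finite groups, so there are two main results.

\begin{thmA}
There is no algorithm that decides whether a given word is concise.
In fact, the set of concise words in at most $410$ variables is not recursively enumerable.
\end{thmA}

\begin{thmB}
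There is no algorithm that decides, for given words $k$ and $u$, whether $u$ is a law in every finite group in which $k$ is a law.
The same is true if only finite soluble groups of derived length at most $6$ are considered.
\end{thmB}

Words are elements of the free group $F$ of countable rank.
As in \cite{Fe-Pi2}, we denote by $w\{G\}$ the set of values of $w$ in a group $G$, and by $w(G)$ the subgroup they generate.
Thus $w$ is \emph{concise} if the finiteness of $w\{G\}$ always forces that of $w(G)$.
It is \emph{semiconcise} if it always forces that of $[w(G),G]$, see \cite{DST}.
We use $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, and $\delta_d$ is the $d$th derived word, in $2^d$ variables.
We write $w_1\ast\cdots\ast w_m$ for the product of copies of $w_1,\ldots,w_m$ in disjoint sets of variables.
Every value of a factor is a value of this product, and the product is a law in a group if and only if all the factors are.
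In a wreath product $I\wr T=I^T\rtimes T$, the action on the base group is given by $f^t(x)=f(xt^{-1})$.

Hall proved that all words outside $F'$ are concise, and conjectured that every word is.
Ivanov \cite{Iv} disproved the conjecture, and the families known to be concise have grown slowly.
They include the outer commutator words \cite{Wi,Fe-Mo} and, by recent work of Fern\'andez-Alcober and Pintonello \cite{Fe-Pi,Fe-Pi2}, the outer commutators of non-commutator words in disjoint variables.
Theorem A shows that no effective list of such families can be complete.
As for Theorem B, the corresponding problem was shown to be undecidable for arbitrary groups by Kleiman \cite{Kl}, and for finite semigroups by Albert, Baldinger and Rhodes \cite{ABR}.
Slobodskoi \cite{Sl} proved that the universal theory of finite groups is undecidable, but in that problem the hypotheses are relations between fixed elements rather than laws.
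We know of no earlier proof of Theorem B.
We do not settle whether every word is concise in residually finite groups (see \cite[p.~15]{Se}), nor whether all Engel words are concise.

Apart from textbook facts, we use two published results.
One is the undecidability of the periodic tiling problem, which is stated below, before Theorem \ref{tilings}.
The other is Olshanskii's counterexample to Hall's conjecture, see \cite[Theorem 39.7]{Ol} and also \cite{Pi-Sh}.

\begin{thm}[Olshanskii]
\label{olshanskii}
There exists a word $o(x,y)$ that is not concise and is congruent to $[x,y]$ modulo $F''$.
\end{thm}

The congruence can be read off from Olshanskii's word, which is a product of factors $[x,y]^{\pm1}$, with total exponent $1$, and of powers of a word in $F''$.
We fix this word $o$ once and for all.

The link between Theorems A and B is the conciseness criterion in Theorem \ref{criterion}.
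It requires two lemmas.

\begin{lem}
\label{dihedral}
Let $D$ be the dihedral group of order $4e$, let $I$ be a group and let $g\in I$.
Then the word $[x,y]^e$ has a value $b$ in $I\wr D$ such that $b\in I^D$ and $b(1)=g$.
\end{lem}

\begin{proof}
Write $D=\langle\rho,\iota\rangle$, where $\rho$ has order $2e$ and $\iota$ is an involution inverting $\rho$.
Let $f\in I^D$ have value $g$ at $1$ and be trivial elsewhere.
Then
\[
[\rho,\iota f]=\rho^{-2}f_1,
\qquad\text{where } f_1=(f^{-1})^{\rho^{-1}}f.
\]
Since $\rho^{-2}$ has order $e$, the element $b=[\rho,\iota f]^e$ is the product, in some order, of the conjugates $f_1^t$ with $t\in\langle\rho^2\rangle$.
The support of $f_1$ lies in $\{1,\rho^{-1}\}$ and $\rho^{-1}\notin\langle\rho^2\rangle$, so $b(1)=f_1(1)=g$.
\end{proof}

The proof of the next lemma uses the simplest instance of the series, with sections on which a word is linear, that underlie \cite{Fe-Mo} and \cite{Fe-Pi2}.

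\begin{lem}
\label{homomorphisms}
Let $d,e\ge1$, let $G$ be a group, and let $r\in F'$ be a word whose values in $G$ include those of $\delta_d$ and those of $[x,y]^e$.
If $\psi$ is a homomorphism from $r(G)$ to a torsion-free abelian group and $\psi(r\{G\})$ is finite, then $\psi$ is trivial.
\end{lem}

\begin{proof}
Put $U=r(G)$.
We have $G^{(d)}\le U\le G'$, so $\psi$ is trivial on $G^{(d+1)}$.
Consider the series
\[
G^{(d+1)}\le [G^{(d)},G]\le G^{(d)}\le\cdots\le G''\le [G',G]\le G'.
\]
Each section $S/S_0$ of this series is abelian and is generated by commutators $[a,b]$ such that
\begin{equation}
\label{linearity}
[a^j,b]\equiv[a,b]^j \pmod{S_0}\qquad\text{for all } j\in\Z.
\end{equation}
Indeed, we take $a\in G^{(i)}$ and $b\in G$ for the section $[G^{(i)},G]/G^{(i+1)}$, and $a,b\in G^{(i-1)}$ for the central section $G^{(i)}/[G^{(i)},G]$.

It suffices to show that if $\psi$ is trivial on $U\cap S_0$, then it is trivial on $U\cap S$.
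Let $[a,b]$ be one of the above generators.
Both $[a^j,b]^e$ and $[a,b]^{ej}$ belong to $U$, and by \eqref{linearity} they have the same image under $\psi$.
Hence all powers of $\psi([a,b]^e)$ lie in the finite set $\psi(r\{G\})$, and so $\psi([a,b]^e)=1$.
If $y\in U\cap S$, then $y^e$ is congruent modulo $U\cap S_0$ to a product of elements $[a,b]^{\pm e}$.
Thus $\psi(y)^e=1$, and $\psi(y)=1$.
\end{proof}

In the following theorem, the idea of taking the wreath product of a counterexample to Hall's conjecture with a finite group comes from \cite{BKS}; see also \cite{DST}.

\begin{thm}
\label{criterion}
Let $k\in F''$ and $u\in F'$ be words, and let $d\ge2$ and $e\ge1$.
Put
\[
\kappa=\delta_d\ast[x,y]^e\ast k,
\qquad
r=\kappa\ast u,
\qquad
w=[\,o(\kappa_1,\kappa_2),\,r\,],
\]
where $\kappa_1$ and $\kappa_2$ are copies of $\kappa$, and $\kappa_1$, $\kappa_2$ and $r$ are in disjoint sets of variables.
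Then the following are equivalent:
\begin{enumerate}
\item[(i)] $w$ is concise.
\item[(ii)] $w$ is semiconcise.
\item[(iii)] $u$ is a law in every finite group in which $\kappa$ is a law.
\end{enumerate}
\end{thm}

\begin{proof}
We write $\mu=o(\kappa_1,\kappa_2)$, so that $w=[\mu,r]$.
Clearly (i) implies (ii).

Suppose that (iii) fails.
Let $K$ be a finite group in which $\kappa$ is a law and $u$ has a non-trivial value $y$.
By Theorem \ref{olshanskii} there is a group $I$ such that $o\{I\}$ is finite and $o(I)$ is infinite.
A finite normal set of elements of finite order generates a finite subgroup, by Dietzmann's lemma.
Hence some value $o(g_1,g_2)$ has infinite order.
Let $D$ be the dihedral group of order $4e$, and put
\[
G=I\wr(D\times K).
\]
Since $D$ is metabelian and $|D'|=e$, the word $\kappa$ is a law in $D\times K$.
So all values of $\kappa$ in $G$ lie in the base group, and every value of $\mu$ is a function from $D\times K$ to $o\{I\}$.
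It follows that the normal subset $\mu\{G\}$ is finite, and therefore so is $w\{G\}\subseteq\mu\{G\}^{-1}\mu\{G\}$.

The functions supported on $D$ generate, together with $D$, a copy of $I\wr D$.
By Lemma \ref{dihedral}, there are values $b_1$ and $b_2$ of $\kappa$ that are supported on $D$ and satisfy $b_i(1)=g_i$.
Then $a=o(b_1,b_2)$ is a value of $\mu$ supported on $D$, and $a(1)$ has infinite order.
As $y$ is a value of $r$, we have $[[a,y],y]\in[w(G),G]$.
The value of this function at $1$ is $a(1)^2$ if $y^2=1$, and $a(1)$ otherwise.
Thus $[w(G),G]$ is infinite, and (ii) fails.

Now assume that (iii) holds, and let $G$ be a group such that $w\{G\}$ is finite.
Put $M=w(G)=[\mu(G),r(G)]$.
Then $M$ is finitely generated and $|G:C_G(M)|$ is finite, so $M'$ is finite by Schur's theorem.
After factoring out a finite normal subgroup, we may assume that $M$ is free abelian of finite rank, and we have to prove that $M=1$.

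Let $n$ be the number of variables of $w$.
There are elements $\lambda_1,\ldots,\lambda_n$ of the group ring $\Z F$ such that
\begin{equation}
\label{fox}
w(g_1m_1,\ldots,g_nm_n)=w(g_1,\ldots,g_n)\prod_{i=1}^n m_i^{\lambda_i(g_1,\ldots,g_n)}
\end{equation}
holds in any group, as long as the $m_i$ belong to an abelian normal subgroup.
Since $w\{G\}$ is finite and $M$ is torsion-free, all the elements $\lambda_i(g_1,\ldots,g_n)$ with $g_j\in G$ annihilate $M$.
By Maschke's theorem, $M\otimes\mathbb{Q}$ is a direct sum of irreducible $\mathbb{Q}G$-modules.
Let $X$ be one of them, let $Q$ be the finite group of automorphisms that $G$ induces on $X$, and put $P=X\rtimes Q$.
The word $w$ is a law in $Q$, because $M$ acts trivially on $X$.
By \eqref{fox}, it is also a law in $P$, that is, $[\mu(P),r(P)]=1$.

We claim that $r(Q)=1$.
Otherwise, irreducibility gives $[X,r(Q)]=X$ and $C_X(r(Q))=1$.
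Then $r(P)$ contains both $X$ and $r(Q)$.
Since $C_P(X)=X$, it follows that $\mu(P)\le C_X(r(Q))=1$.
Suppose that $\kappa$ has a non-trivial value $g$ in $Q$.
As $g$ has finite order and $X$ is a rational vector space, there exists $x\in X$ with $[[x,g],g]\ne1$.
The element $h=[x,g]^e$ is a value of $\kappa$ in $P$, so $o(h,g)$ is a value of $\mu$.
But $h$ and $g$ lie in the metabelian group $X\langle g\rangle$, and hence
\[
o(h,g)=[h,g]=[[x,g],g]^e\ne1.
\]
This contradicts $\mu(P)=1$, so $\kappa$ is a law in $Q$.
By (iii), $u$ is then a law in $Q$ as well, and $r(Q)=1$ after all.

The claim shows that $r(G)$ centralizes $M$.
Consequently, for every value $a$ of $\mu$, the map $y\mapsto[a,y]$ is a homomorphism from $r(G)$ to $M$.
It maps $r\{G\}$ into the finite set $w\{G\}$, so it is trivial by Lemma \ref{homomorphisms}.
Thus all values of $w$ are trivial, and (i) holds.
\end{proof}

\vspace{10pt}

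It remains to see that condition (iii) is undecidable.
For this we construct finite soluble groups in which a fixed word computes an arbitrary class function.
The strategy of prescribing the central values of a word in a soluble group, in order to make laws carry out a computation, is due to Kleiman \cite{Kl}.

From now on, $D=\langle\rho,\iota\rangle$ is the dihedral group of order $8$.
Given $L\ge1$, we put $H=D^L$ and identify $H'$ with $\F_2^L$.
For a finite group $T$, the subgroup $V=(H')^T$ of $H\wr T$ is normal and elementary abelian, and it is centralized by the base group.
We let $\epsilon(f)\in\F_2^L$ be the sum of the values of $f\in V$, and we denote the standard bilinear form on $\F_2^L$ by a dot.

\begin{lem}
\label{class functions}
Let $T$ be a finite group such that $T'$ is an elementary abelian $2$-group.
Let $\varphi:T\to\F_2^L$ be a non-zero class function that vanishes outside $T'\smallsetminus\{1\}$.
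Then there exist a finite group $E$, an epimorphism $\pi:E\to H\wr T$ and a central involution $\zeta\in E$ such that:
\begin{enumerate}
\item[(i)]
$E$ is soluble of derived length at most $5$, and the exponent of $E'$ divides $16$.
\item[(ii)]
If $f\in\pi^{-1}(V)$ and $t\in E'$, and $\bar t$ is the image of $t$ in $T$, then
\[
[f,f^t]=\zeta^{\,\epsilon(\pi(f))\cdot\varphi(\bar t)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Using subscripts for the coordinates in $\F_2^L$, we define a bilinear form on $V$ by
\[
\omega(f,f')=\sum_{j=1}^L\ \sum_{x,y\in T}f_j(x)\,f'_j(y)\,\varphi_j(xy^{-1}).
\]
It is non-zero and invariant under $H\wr T$.
Since $\varphi$ is supported on involutions, we have $\varphi(x^{-1})=\varphi(x)$ for all $x\in T$.
If $t\in T'$ then $t=t^{-1}$, and so
\[
\omega(f,f^t)=\sum_{j=1}^L\ \sum_{x,y\in T}f_j(x)\,f_j(y)\,\varphi_j(xty^{-1}).
\]
Here $ytx^{-1}$ is the inverse of $xty^{-1}$, so the terms for $(x,y)$ and $(y,x)$ cancel when $x\ne y$.
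As $\varphi$ is a class function, the remaining terms give
\begin{equation}
\label{omega}
\omega(f,f^t)=\epsilon(f)\cdot\varphi(t)
\qquad\text{for all $f\in V$ and $t\in T'$.}
\end{equation}
The case $t=1$ shows that $\omega$ is alternating.

Let $\pi:F_0\to H\wr T$ be an epimorphism from a free group of finite rank, and put $R=\pi^{-1}(V)$.
Then $R$ is free of finite rank, so $R'/\gamma_3(R)$ is the exterior square of $R/R'$.
Hence there is a homomorphism from $R'$ onto $\F_2$ sending $[x,y]$ to $\omega(\pi(x),\pi(y))$ for all $x,y\in R$.
By the invariance of $\omega$, its kernel $N_0$ is normal in $F_0$, and $R'/N_0$ is a central subgroup of order $2$ of $F_0/N_0$.
It follows that $x\mapsto x^4$ is an endomorphism of $R/N_0$.
Its image $N/N_0$ is normal in $F_0/N_0$, and it meets $R'/N_0$ trivially because $R/R'$ is torsion-free.

We put $E=F_0/N$, and we let $\zeta$ be the generator of $R'N/N$.
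Since $V$ is elementary abelian, $\pi$ induces an epimorphism from $E$ to $H\wr T$, and (ii) follows from \eqref{omega}.
Finally, $R/N$ is a finite group of class $2$ and exponent dividing $4$, and $F_0/R\cong(H/H')\wr T$ is an extension of an elementary abelian $2$-group by the metabelian group $T$.
This gives (i).
\end{proof}

Next we show how to impose Boolean conditions on such central values by means of laws.
Consider the words
\begin{align*}
\beta&=\big[[x_1,x_2]^2,[x_3,x_4]^2\big],
&
\phi&=\big[\beta,\beta^{[x_5,x_6][x_7,x_8]}\big],
\\
\eta&=[\phi,x_9],
&
k_0&=[\eta_1,\eta_2]\ast\eta^3\ast[\eta_1,\phi^2],
\end{align*}
where $\eta_1$ and $\eta_2$ are copies of $\eta$ in new and disjoint sets of variables.
All of them lie in $F''$, and $k_0$ has $44$ variables.

Let $G$ be a finite group in which $k_0$ is a law.
Then $\eta(G)=[\phi(G),G]$ is an elementary abelian $3$-group that contains $\phi(G)'$ and is centralized by the squares of the values of $\phi$.
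Thus $\phi(G)$ induces an elementary abelian $2$-group of automorphisms on $\eta(G)$.
It follows that $\eta(G)$ is the direct product of the eigenspaces
\[
Y_\chi=\{y\in\eta(G)\mid y^x=y^{(-1)^{\chi(x)}}\text{ for all }x\in\phi(G)\},
\]
where $\chi$ runs over the homomorphisms from $\phi(G)$ to $\F_2$.
We call $\chi$ a \emph{weight} of $G$ if $Y_\chi\ne1$.

\begin{lem}
\label{boolean}
Let $\phi_1,\ldots,\phi_m\in\phi\{F\}$ be words in a common set of $n$ variables, and let $\cA\subseteq\F_2^m$.
Then one can compute a word $\eta_{\cA}\in F''$, in at most $n+9$ variables, with the following property.
If $G$ is a finite group in which $k_0$ is a law, then $\eta_{\cA}$ is a law in $G$ if and only if
\[
\big(\chi(\phi_1(\mathbf{g})),\ldots,\chi(\phi_m(\mathbf{g}))\big)\notin\cA
\]
for every weight $\chi$ of $G$ and every $n$-tuple $\mathbf{g}$ of elements of $G$.
\end{lem}

\begin{proof}
Expand the element
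\[
\lambda=\sum_{(p_1,\ldots,p_m)\in\cA}\ \prod_{i=1}^m\big(1+(-1)^{p_i}\phi_i\big)
\]
of $\Z F$ in the form $\sum_j n_jw_j$, with $n_j\in\Z$ and $w_j\in F$.
Put $\eta_{\cA}=\prod_j(\eta^{n_j})^{w_j}$, where $\eta$ is written in new variables.
Since the values of $\eta$ generate the abelian group $\eta(G)$, this word is a law in $G$ if and only if $\lambda(\mathbf{g})$ annihilates $\eta(G)$ for every $\mathbf{g}$.
Now $\lambda(\mathbf{g})$ acts on the $3$-group $Y_\chi$ as the scalar $2^m$ if the vector in the statement belongs to $\cA$, and as $0$ otherwise.
\end{proof}

The vector $\epsilon(\pi(f))$ in Lemma \ref{class functions} depends on the substitution made in the word, so a law only has access to $\varphi$ up to an unknown linear map.
The following lemma removes this ambiguity.

\begin{lem}
\label{rigid}
For every $L\ge9$ there is a subset $\cC$ of $\F_2^L$, with $0\in\cC$ and $|\cC|>2^{L-1}$, such that the identity is the only linear map $\Lambda:\F_2^L\to\F_2^L$ satisfying $\cC\subseteq\Lambda(\cC)$.
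\end{lem}

\begin{proof}
There are $2^{2^L-2}$ subsets $\cC$ that contain $0$ and have more than $2^{L-1}$ elements.
Each of them spans $\F_2^L$, so $\cC\subseteq\Lambda(\cC)$ implies that $\Lambda$ is invertible and $\Lambda(\cC)=\cC$.
An invertible linear map other than the identity fixes at most $2^{L-1}$ vectors, and hence has at most $3\cdot2^{L-2}$ orbits.
Thus fewer than $2^{L^2+3\cdot2^{L-2}}$ subsets are invariant under some such map.
The result follows, since $L^2+3\cdot2^{L-2}<2^L-2$ for $L\ge9$.
\end{proof}

\vspace{10pt}

A \emph{tiling system} is a finite set $\cT$ together with two relations $\cH,\cV\subseteq\cT\times\cT$.
Put $e_1=(1,0)$ and $e_2=(0,1)$.
A \emph{periodic tiling} is a map $\tau:(\Z/N\Z)^2\to\cT$, for some $N\ge2$, such that
\[
(\tau(q),\tau(q+e_1))\in\cH
\quad\text{and}\quad
(\tau(q),\tau(q+e_2))\in\cV
\]
for all $q$.
Gurevich and Koryakov \cite{Gu-Ko} proved that no algorithm decides whether a tiling system has a periodic tiling.
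The systems that have one can obviously be enumerated, so those that have none do not form a recursively enumerable set.

\begin{thm}
\label{tilings}
Given a tiling system, one can compute words $k,u\in F''$, in at most $64$ and $20$ variables respectively, such that the following are equivalent:
\begin{enumerate}
\item[(i)]
The system has a periodic tiling.
\item[(ii)]
There is a finite group in which $k$ is a law and $u$ is not.
\item[(iii)]
There is a finite group in which $\delta_6$, $[x,y]^{48}$ and $k$ are laws and $u$ is not.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $L\ge9$ with $2^{L-1}\ge4|\cT|+2$, and find by search a set $\cC$ as in Lemma \ref{rigid}.
List its non-zero elements as $\mathsf{a},\mathsf{b},\mathsf{c}_1,\ldots,\mathsf{c}_J$.
Since $J\ge4|\cT|$, we can fix an injection
\[
\cT\times\{0,1,2,3\}\longrightarrow\{\mathsf{c}_1,\ldots,\mathsf{c}_J\},
\qquad
(\theta,i)\longmapsto\langle\theta,i\rangle.
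\]
We use eleven variables $z_1,z_2,z_3,z_4,s,a,b,c,h,v,g$.
For $1\le i\le L$, and for any word $x$ in these variables, put
\[
\beta_i=\big[[z_1,z_2]^2,([z_3,z_4]^2)^{s^i}\big]
\qquad\text{and}\qquad
p(x)=[a,s]\,[b,s]^x.
\]
If $t$ is a product of at most two commutators, then the words $[\beta_i,\beta_i^t]$ belong to $\phi\{F\}$.
Hence, given a finite group $G$ in which $k_0$ is a law, a weight $\chi$ of $G$ and an assignment of elements of $G$ to the variables, we can define the \emph{color} of $t$ as
\[
\col(t)=\big(\chi([\beta_1,\beta_1^t]),\ldots,\chi([\beta_L,\beta_L^t])\big)\in\F_2^L.
\]
We say that the assignment is \emph{calibrated} for $\chi$ if the following hold:
\begin{enumerate}
\item[(a)]
$\col([a,s])=\mathsf{a}$, $\col([b,s])=\mathsf{b}$, and $\col([c,s^j])=\mathsf{c}_j$ for $j=1,\ldots,J$.
\item[(b)]
The colors of $p(1)$, $p(h)$ and $p(v)$ are of the form $\langle\theta_0,0\rangle$, $\langle\theta_1,1\rangle$ and $\langle\theta_2,2\rangle$, respectively.
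\end{enumerate}
We say that it is \emph{matching} for $\chi$ if:
\begin{enumerate}
\item[(c)]
The colors of $p(g)$, $p(gh)$ and $p(vg)$ are of the form $\langle\theta,i\rangle$, $\langle\theta',i'\rangle$ and $\langle\theta'',i''\rangle$, respectively, with $(\theta,\theta')\in\cH$ and $(\theta,\theta'')\in\cV$.
\end{enumerate}
These are explicit conditions on the values of $\chi$ at a finite list of words from $\phi\{F\}$.
By Lemma \ref{boolean}, we can compute words $u,k_1\in F''$, each in at most $20$ variables, such that in every finite group in which $k_0$ is a law:
\begin{itemize}
\item
$u$ is a law if and only if no assignment is calibrated for any weight.
\item
$k_1$ is a law if and only if every assignment that is calibrated for a weight is also matching for that weight.
\end{itemize}
We put $k=k_0\ast k_1$.
It is obvious that (iii) implies (ii).

Assume that (ii) holds in a finite group $G$.
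Then some assignment is calibrated for some weight.
Conditions (a) and (b) do not involve the variable $g$, so (c) holds whatever element of $G$ is assigned to $g$.
Keeping the other variables fixed, we let $\tau(i,j)\in\cT$ be the first entry of the color of $p(g)$ when $g$ takes the value $v^jh^i$.
Since $(v^jh^i)h=v^jh^{i+1}$ and $v(v^jh^i)=v^{j+1}h^i$, this is a periodic tiling, with $N=|G|$.
Thus (i) holds.

Finally, let $\tau:(\Z/N\Z)^2\to\cT$ be a periodic tiling, and let us construct a group as in (iii).
For $q\in(\Z/N\Z)^2$, let $\ell(q)$ be $0$, $1$ or $2$ if $q$ is $0$, $e_1$ or $e_2$, respectively, and let $\ell(q)=3$ otherwise.
Let $\langle\sigma\rangle$ be cyclic of order $2|\cC|$, and put
\[
A=(\Z/N\Z)^2\times\langle\sigma\rangle,
\qquad
T_1=(C_2\times C_2\times C_2)\wr A,
\qquad
T=T_1\times D\times D.
\]
Then $T'$ is an elementary abelian $2$-group.
Let $\pos:T\to(\Z/N\Z)^2$ be the natural epimorphism.
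The base group of $T_1$ is a free $\F_2A$-module, on generators $m_a$, $m_b$ and $m_c$, say, and its $A$-orbits are conjugacy classes of $T$.
The elements $y_a=[m_a,\sigma]$ and $y_b=[m_b,\sigma]$ have trivial stabilizer in $A$, because $\sigma$ has order greater than $2$.
Also, $[m_c,\sigma^j]$ and $[m_c,\sigma^{j'}]$ are conjugate only if $\sigma^{j'}=\sigma^{\pm j}$.
Hence the elements
\[
y_a,\qquad y_b,\qquad [m_c,\sigma^j]\quad(1\le j\le J),\qquad y_ay_b^x\quad(x\in A)
\]
of $T'$ are non-trivial and pairwise non-conjugate.
We define a class function $\varphi:T\to\cC$ by
\begin{gather*}
\varphi(y_a)=\mathsf{a},
\qquad
\varphi(y_b)=\mathsf{b},
\qquad
\varphi([m_c,\sigma^j])=\mathsf{c}_j,
\\
\varphi(y_ay_b^x)=\big\langle\tau(\pos(x)),\ell(\pos(x))\big\rangle,
\end{gather*}
and by $\varphi=0$ on all other classes.

Let $E$, $\pi$ and $\zeta$ be given by Lemma \ref{class functions}.
Let $Y$ be the non-zero submodule of the regular module $\F_3E$ on which $\zeta$ acts as $-1$, and put
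\[
K=Y\rtimes E.
\]
By part (i) of that lemma, $\delta_6$ and $[x,y]^{48}$ are laws in $K$.
Since $[x,y]^2$ is a law in $T$, all values of $\beta$ in $H\wr T$ lie in $V$.
By part (ii), all values of $\phi$ in $K$ then lie in $Y\langle\zeta\rangle$.
Consequently the values of $\eta$ and of $\phi^2$ lie in $Y$, and $k_0$ is a law in $K$.

Let $\chi:Y\langle\zeta\rangle\to\F_2$ be the homomorphism with kernel $Y$, and let us compute colors with respect to $\chi$.
For an assignment in $K$, let $\Lambda$ be the matrix whose $i$th row is obtained by applying $\epsilon$ to the image of $\beta_i$ in $V$.
Lemma \ref{class functions} gives
\begin{equation}
\label{colors}
\col(t)=\Lambda\,\varphi(\bar t),
\end{equation}
where $\bar t$ is the image of the value of $t$ in $T$.

We first exhibit a calibrated assignment.
It is enough to choose it in $H\wr T$, since it can then be lifted to $E$ in any way.
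We assign $\sigma,m_a,m_b,m_c,e_1,e_2\in T_1$ to $s,a,b,c,h,v$, respectively.
Let $f_1\in H^{T_1}$ take at $\sigma^i$ the value $\rho$ in the $i$th factor of $H=D^L$, for $1\le i\le L$, and be trivial elsewhere.
Let $f_2\in H^{T_1}$ take at $1$ the value $(\iota,\ldots,\iota)$, and be trivial elsewhere.
The functions supported on $T_1\times D\times1$ generate, together with $1\times D\times1$, a copy of $H^{T_1}\wr D$.
So, by Lemma \ref{dihedral} with $e=2$, we can choose $z_1$ and $z_2$ in such a way that $[z_1,z_2]^2$ is a function supported on $T_1\times D\times1$ whose restriction to $T_1$ is $f_1$.
Similarly, we choose $z_3$ and $z_4$ so that $[z_3,z_4]^2$ is supported on $T_1\times1\times D$ and restricts to $f_2$ on $T_1$.
These two sets are invariant under $\sigma$ and intersect in $T_1$.
Hence $\beta_i$ takes the value $[f_1,f_2^{\sigma^i}]$, which is the $i$th basis vector of $\F_2^L$ at $\sigma^i$ and is trivial elsewhere.
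Thus $\Lambda$ is the identity matrix, and (a) and (b) follow from \eqref{colors}.

In particular $\zeta$ is a value of $\phi$.
Therefore $\eta(K)=[Y,\zeta]=Y$ and $\phi(K)=Y\langle\zeta\rangle$, and $\chi$ is the only weight of $K$.
We have shown that $u$ is not a law in $K$.

To see that $k_1$ is a law in $K$, consider an arbitrary calibrated assignment.
By (a) and \eqref{colors} we have $\cC\subseteq\Lambda(\cC)$, so $\Lambda$ is the identity by the choice of $\cC$.
The only class on which $\varphi$ takes the value $\mathsf{a}$ is that of $y_a$, and likewise for $\mathsf{b}$ and $y_b$.
Hence the images of $[a,s]$ and $[b,s]$ in $T$ are $y_a^{t_1}$ and $y_b^{t_2}$, for some $t_1,t_2\in A$.
Putting $q_0=\pos(t_2)-\pos(t_1)$, we obtain, for every word $x$,
\[
\col(p(x))=\big\langle\tau(q_0+\pos(\bar x)),\ \ell(q_0+\pos(\bar x))\big\rangle.
\]
Now (b) forces $q_0=0$, $\pos(\bar h)=e_1$ and $\pos(\bar v)=e_2$.
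If $q=\pos(\bar g)$, then the colors of $p(g)$, $p(gh)$ and $p(vg)$ have first entries $\tau(q)$, $\tau(q+e_1)$ and $\tau(q+e_2)$.
Since $\tau$ is a tiling, the assignment is matching.
Thus $k$ is a law in $K$, and (iii) holds.
\end{proof}

Theorem B is immediate from Theorem \ref{tilings} and the theorem of Gurevich and Koryakov.
Theorem A is contained in the first of the following corollaries.

\begin{cor}
\label{main}
Given a tiling system, one can compute a word in at most $410$ variables which is concise if the system has no periodic tiling, and is not even semiconcise if it has one.
Hence neither the concise words nor the semiconcise words in at most $410$ variables form a recursively enumerable set.
\end{cor}

\begin{proof}
Apply Theorem \ref{criterion}, with $d=6$ and $e=48$, to the words $k$ and $u$ of Theorem \ref{tilings}.
The word $\kappa$ has at most $64+2+64=130$ variables, so $w$ has at most $3\cdot130+20=410$.
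\end{proof}

In Ivanov's counterexample the word has only two values.
In general, the number of values that is needed to witness the failure of conciseness cannot be bounded effectively.

\begin{cor}
\label{values}
There is no recursive function $f$ with the following property: for every non-concise word $w$ of length $n$, there is a group $G$ such that $|w\{G\}|\le f(n)$ and $w(G)$ is infinite.
\end{cor}

\begin{proof}
Call a pair $(w,m)$ good if $w(G)$ is finite for all groups $G$ with $|w\{G\}|\le m$.
The latter inequality is expressed by a first-order sentence.
By the compactness theorem and Dietzmann's lemma, $(w,m)$ is good if and only if this sentence and the group axioms imply the law $w^j=1$ for some $j\ge1$.
Hence the good pairs form a recursively enumerable set, by the completeness theorem.
If $f$ existed, a word $w$ of length $n$ would be concise exactly when $(w,f(n))$ is good, in contradiction with Corollary \ref{main}.
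\end{proof}

\vskip 0.4 true cm

\end{document}
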